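\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\II}{\mathrm{II}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question}{Question}

\title[Minimal surfaces and hemispheres at unequal angles]{Minimal surfaces in the 3-sphere and\\ hemispheres at unequal angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all sufficiently large integers $k$ and $m$ we construct a closed embedded minimal surface of genus $2km-k-m+1$ in the round $3$-sphere which is not a Lawson surface. Outside the tube of radius $4k/m$ around a great circle it consists of $2k$ minimal discs. This gives a negative answer to a uniqueness question of Kapouleas. For $k$ fixed and $m\to\infty$ the surfaces converge with multiplicity one to $2k$ hemispheres with a common boundary, which meet at two different, alternating angles. For even $k$ the limit is a union of great spheres that are not equally spaced. For odd $k$ it is not the image of any smooth closed immersed minimal surface. The surfaces are obtained from Karcher's doubly periodic Scherk surface of genus one, whose symmetric Jacobi fields we determine.
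\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A sequence of closed embedded minimal surfaces in the round $3$-sphere $\Sp^3$ with bounded area subconverges to a stationary varifold. When the genus is unbounded this limit can be singular, and it is a basic problem to decide which singular configurations occur and which surfaces lie close to them. The oldest examples are the surfaces $\xi_{k-1,m-1}$ of Lawson \cite{Lawson}, of genus $(k-1)(m-1)$. As $m\to\infty$ they converge to $k$ great spheres meeting at equal angles along a great circle $C$. All of their handles collect near $C$, and what remains are $2k$ discs. In his survey on gluing constructions Kapouleas asked whether this picture characterizes them \cite[Question 4.4]{Kap}. The question was recently raised again by Bernstein and Ketover \cite{BK}, whose formulation we follow.

\begin{question}
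Are the Lawson surfaces the only closed embedded minimal surfaces in $\Sp^3$ that consist of minimal discs in the complement of a neighborhood of a great circle?
\end{question}

Several results point towards rigidity. Kapouleas and Wiygul \cite{KW1} showed that a Lawson surface is determined by its symmetries and its genus. For two sheets, the theorems of Meeks--Wolf \cite{MW} and Bi \cite{Bi} leave only Scherk's singly periodic surfaces as Euclidean models along $C$. Charlton, Heller, Heller and Traizet \cite{CHHT} desingularized two great spheres meeting at an arbitrary angle by surfaces of constant mean curvature, but in their families the mean curvature vanishes only at the right angle. Other desingularizations in $\Sp^3$, such as those of Choe--Soret \cite{CS} and Kapouleas--Wiygul \cite{KW2}, converge to unions of Clifford tori. Limits made of hemispheres that do not fit together to great spheres do occur in codimension two, for non-orientable surfaces in $\Sp^4$, by work of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}.

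We show that the answer to the Question is no, however thin the neighborhood is required to be. Let $D_k\times D_m$ be the product of dihedral groups described in Section \ref{sec:prelim}. It is the reflection group of $\xi_{k-1,m-1}$.

\begin{theorem}[Existence]\label{thm:existence}
There is an integer $k_0$ such that for all $k,m\geq k_0$ there exists a closed, connected, embedded minimal surface $\Sigma_{k,m}\subset\Sp^3$ with the following properties:
\begin{itemize}
\item $\Sigma_{k,m}$ has genus $2km-k-m+1$ and is invariant under $D_k\times D_m$;
\item if $4k/m\leq\varrho<\pi/2$, the set of points of $\Sigma_{k,m}$ at distance at least $\varrho$ from $C$ is a union of $2k$ disjoint minimal discs;
\item $\Sigma_{k,m}$ is not congruent to any Lawson surface.
\end{itemize}
\end{theorem}

The new surfaces already differ from Lawson's in the limit. Let $\mathcal H_\theta$, $\theta\in\R/2\pi\Z$, be the hemisphere with boundary $C$ that leaves $C$ at the angle $\theta$.

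\begin{theorem}[Limit]\label{thm:limit}
For every $k\geq k_0$ there is a number $\vartheta_k\in(\tfrac\pi4,\tfrac\pi2)$ such that
\[
\lim_{m\to\infty}\Sigma_{k,m}=\sum_{j=0}^{k-1}\Big(\mathcal H_{(2\pi j+\vartheta_k)/k}+\mathcal H_{(2\pi j-\vartheta_k)/k}\Big)
\]
as varifolds, and smoothly away from $C$. The angles between consecutive hemispheres are alternately $2\vartheta_k/k$ and $2(\pi-\vartheta_k)/k$, and these are different. As $k\to\infty$, $\vartheta_k$ converges to the number $\vartheta_\infty\in(\tfrac\pi4,\tfrac\pi2)$ given in \eqref{eq:theta}.
\end{theorem}

The nature of the limit depends on the parity of $k$.

\begin{corollary}\label{cor:parity}
Let $k\geq k_0$.
\begin{itemize}
\item If $k$ is even, there are $k$ great spheres through a common great circle, not equally spaced, whose sum is a limit of closed embedded minimal surfaces.
\item If $k$ is odd, there is a limit of closed embedded minimal surfaces in $\Sp^3$, of area $4\pi k$ and multiplicity one, whose support is not the image of a smooth minimal immersion of a closed surface.
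\end{itemize}
\end{corollary}

\begin{remark}
Our $k_0$ is not explicit. In particular we make no claim about limits with few sheets.
\end{remark}

The idea of the proof is as follows. Near $C$, a surface as in Theorem \ref{thm:limit} should look like a singly periodic minimal surface in $\R^3$ with $2k$ ends. Each end has to close up smoothly at the pole of its hemisphere, and this asks that its asymptotic half-plane contain the axis. Rather than look for singly periodic surfaces satisfying this condition, we let \emph{both} $k$ and $m$ tend to infinity. The quotient of $\Sp^3$ by the rotations in $D_k\times D_m$, suitably rescaled, then converges to a flat $\T^2\times\R$. We stretch the last coordinate so that $C$ and its polar circle are at infinity for all $k$ and $m$. In these coordinates the closing conditions at both circles just say that the ends are bounded graphs, and the minimal surface equation is a small perturbation of the Euclidean one, \emph{uniformly in the ratio} $k/m$. As the Euclidean solution we take Karcher's doubly periodic Scherk surface with one handle. Its ends are not equally spaced, which produces the unequal angles. The main point to check is that it has no bounded symmetric Jacobi field other than the vertical translation. This reduces to the non-vanishing of two beta integrals.

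Treating the reciprocal order of a rotational symmetry as a real parameter, and applying the implicit function theorem where it vanishes, is a technique used for the Lawson surfaces in \cite{HHT,CHHT}, there with loop groups. In $\R^3$ it was used with Weierstra\ss\ data by Yol \cite{Yol}, who obtained in particular singly periodic Karcher--Scherk surfaces with handles from minimal hexagons; compare Remark \ref{rem:tower}. The fundamental piece of $\Sigma_{k,m}$ is also a hexagon. Surfaces with the same reflection groups and pentagonal pieces were found numerically by Bobenko, Heller and Schmitt \cite{BHS}.

The paper is organized as follows. Section \ref{sec:prelim} fixes notation. In Section \ref{sec:model} we describe Karcher's surface, locate its ends and prove its nondegeneracy. In Section \ref{sec:IFT} we deform it to a minimal surface for a family of metrics on $\T^2\times\R$. Section \ref{sec:building} contains the proof of Theorem \ref{thm:existence}, and Section \ref{sec:limit} those of Theorem \ref{thm:limit} and Corollary \ref{cor:parity}. A routine lemma on the Jacobi operator is proved in the appendix.

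\section{Preliminaries}\label{sec:prelim}

\subsection{Coordinates}
We write the points of $\Sp^3\subset\C^2$ as $(\sin r\,e^{\ii\theta},\cos r\,e^{\ii\varphi})$ with $0\le r\le\pi/2$. The round metric is
\[
dr^2+\sin^2r\,d\theta^2+\cos^2r\,d\varphi^2 .
\]
Put $C=\{r=0\}$ and $C^\perp=\{r=\pi/2\}$. Then $r$ is the distance from $C$, and $\mathcal H_\theta$ is the closure of a level set of $\theta$. The group $D_k\times D_m$ is generated by
\[
\theta\mapsto-\theta,\qquad\theta\mapsto\theta+\tfrac{2\pi}k,\qquad\varphi\mapsto-\varphi,\qquad\varphi\mapsto\varphi+\tfrac{2\pi}m .
\]

Let $\T^2=(\R/2\pi\Z)^2$, and let $(x,y,z)$ be the coordinates on $\T^2\times\R$. An object on $\T^2\times\R$ is called \emph{symmetric} if it is invariant under the two reflections $x\mapsto-x$ and $y\mapsto-y$. The mean curvature vector of a surface with unit normal $N$ is written $HN$, where $H$ is the sum of the principal curvatures. The Jacobi operator in a flat ambient space is $J=\Delta+|\II|^2$.

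\subsection{Two constants}
The beta integrals
\begin{equation}\label{eq:AB}
\begin{split}
A&=\int_0^\infty\frac{v^{-1/2}\,dv}{(1+v^2)^{3/2}}=\int_0^\infty\frac{v^{3/2}\,dv}{(1+v^2)^{3/2}}=\frac{\Gamma(1/4)^2}{4\sqrt\pi}=1.854\ldots,\\
B&=\int_0^\infty\frac{v^{1/2}\,dv}{(1+v^2)^{3/2}}=\frac{\Gamma(3/4)^2}{\sqrt\pi}=0.847\ldots
\end{split}
\end{equation}
will appear twice. We only need that $1.85<A<1.86$ and $0<B<0.85$.

\section{Karcher's doubly periodic Scherk surface}\label{sec:model}

The surface of this section is due to Karcher; see Weber and Wolf \cite{WW}, who extended it to all genera. We need quantitative information on its parameter and on its ends, so we derive it from the beginning.

\subsection{The Weierstra\ss\ data}
For $q>0$ put $Q=\sqrt{1+q^2}$ and $c=\operatorname{arsinh}q$, so that $\cosh c=Q$. On the strip $S=\{w=s+\ii\tau\mid 0\le\tau\le\pi\}$ let
\begin{equation}\label{eq:g}
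g^2=\frac{\cosh w-Q}{\sinh w}=1-\frac{Q-1}{\zeta-1}-\frac{Q+1}{\zeta+1},\qquad\zeta=e^w .
\end{equation}
The last expression shows that $\Im(g^2)>0$ in the interior of $S$. We choose the root with $\Re g>0$ and $\Im g>0$ there. It satisfies $g\to1$ as $s\to+\infty$ and $g\to\ii$ as $s\to-\infty$. Consider the minimal immersion
\begin{equation}\label{eq:X}
X=(x,y,z)=\Re\int_0^w\Big(\tfrac12(g^{-1}-g),\,-\tfrac\ii2(g^{-1}+g),\,1\Big)\,dw,
\end{equation}
whose unit normal is
\[
N=(N_1,N_2,N_3)=\frac{(2\Re g,\,-2\Im g,\,|g|^2-1)}{1+|g|^2}.
\]
We have $z=s$ and
\begin{equation}\label{eq:derivatives}
\begin{aligned}
x_s&=\tfrac12(|g|^{-2}-1)\Re g,&\qquad x_\tau&=\tfrac12(1+|g|^{-2})\Im g,\\
y_s&=\tfrac12(1-|g|^{-2})\Im g,& y_\tau&=\tfrac12(1+|g|^{-2})\Re g .
\end{aligned}
\end{equation}
Since $g(-\bar w)=\ii\,\overline{g(w)}$, these formulas give
\begin{equation}\label{eq:diagonal}
x(-\bar w)=y(w).
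\end{equation}
The zeros and poles $-c,0,c,\ii\pi$ of $g$ cut $\partial S$ into six sides. On those with $s>0$ we read off from \eqref{eq:g}:
\begin{itemize}
\item on $(0,c)$, $g$ is imaginary and $|g|$ decreases from $\infty$ to $0$;
\item on $(c,\infty)$, $g$ is real and increases from $0$ to $1$;
\item on $(0,\infty)+\ii\pi$, $g$ is real and greater than $1$.
\end{itemize}
By \eqref{eq:derivatives}, $x$ is constant on the sides where $g$ is imaginary, and $y$ is constant on those where $g$ is real.

\subsection{The period problem}

\begin{proposition}\label{prop:period}
There is a unique $q\in(1,2)$ such that $y(c)=0$. For this $q$, the limit of $x$ as $s\to+\infty$ is
\begin{equation}\label{eq:theta}
\vartheta_\infty=\frac\pi4+\frac Q2\int_0^1\frac{\sqrt v\,dv}{(1+v)\sqrt{v^2+q^2}}\ \in\ \Big(\frac\pi4,\frac\pi2\Big).
\end{equation}
\end{proposition}

\begin{proof}
We use $v=|g|^2$ as variable and write $R=\sqrt{v^2+q^2}$. On $(0,c)$ we have $v\sinh s+\cosh s=Q$. Hence $v\cosh s+\sinh s=R$, and
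\[
(v^2-1)\sinh s=vQ-R,\qquad R\,ds=-\sinh s\,dv .
\]
Therefore
\[
2y(c)=\int_0^c\big(|g|-|g|^{-1}\big)ds=\int_0^\infty\frac{vQ-R}{\sqrt v\,(1+v)R}\,dv=I(q)-\pi,
\]
where
\[
I(q)=Q\int_0^\infty\frac{\sqrt v\,dv}{(1+v)R}.
\]
Averaging the integral for $I(1)$ with its transform under $v\mapsto1/v$ gives
\[
I(1)=\frac{\sqrt2}2\int_0^\infty\frac{dv}{\sqrt{v(1+v^2)}}=\sqrt2\,A\in(2.61,\,2.64).
\]
From $\partial_q(Q/R)=q(v^2-1)/(QR^3)$ we obtain
\[
I'(q)=\frac qQ\int_0^\infty\frac{\sqrt v\,(v-1)}{R^3}\,dv=\frac{Aq-B}{Q\sqrt q}.
\]
For $1\le q\le2$ we have $Aq-B\geq q$, so $I'(q)\geq\sqrt{q/(1+q^2)}\geq\sqrt{2/5}>0.63$. Thus $I$ is increasing on $[1,2]$ and $I(1)<\pi<3.24<I(2)$. This proves the first statement.

On $(c,\infty)$ we have $\cosh s-v\sinh s=Q$ and $\sinh s-v\cosh s=R$, so that $(1-v^2)\sinh s=R+vQ$ and $R\,ds=\sinh s\,dv$. Since $x(c)=0$,
\[
\lim_{s\to\infty}x=\frac12\int_c^\infty(g^{-1}-g)\,ds=\frac12\int_0^1\frac{R+vQ}{\sqrt v\,(1+v)R}\,dv .
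\]
This is the expression in \eqref{eq:theta}. The limit does not depend on $\tau$ because $x_\tau\to0$. Finally,
\[
\int_0^1\frac{\sqrt v\,dv}{(1+v)R}=\int_1^\infty\frac{dv}{\sqrt v\,(1+v)\sqrt{1+q^2v^2}}<\int_1^\infty\frac{\sqrt v\,dv}{(1+v)R},
\]
because $v^2+q^2<v^2(1+q^2v^2)$ for $v>1$. The outer two integrals add up to $I(q)/Q=\pi/Q$. Hence the first is less than $\pi/(2Q)$, and $\vartheta_\infty<\pi/2$.
\end{proof}

From now on $q$ is the number given by Proposition \ref{prop:period}.

\subsection{Embeddedness}
Let $\overline M$ be the compact Riemann surface defined by the relation \eqref{eq:g} between $g$ and $\zeta$. With $\eta=(g^2-1)\zeta+Q$ it becomes the torus
\begin{equation}\label{eq:curve}
\eta^2=g^4+q^2 .
\end{equation}
The two involutions $(g,\zeta)\mapsto(\pm\bar g,\bar\zeta)$, that is $(g,\eta)\mapsto(\pm\bar g,\bar\eta)$, tile $\overline M$ by four copies of the hexagon $S$. Let $M$ be $\overline M$ with the four points over $\zeta=0,\infty$ removed.

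\begin{proposition}\label{prop:model}
The map $X$ extends to a proper minimal embedding of $M$ into the flat $\T^2\times\R$, under which the two involutions become $y\mapsto-y$ and $x\mapsto-x$. The sets $M\cap\{z>c\}$ and $M\cap\{z<-c\}$ each consist of two graphs,
\[
x=\pm U^0_+(y,z)\qquad\text{and}\qquad y=\pm U^0_-(x,z),
\]
respectively. The functions $U^0_\pm$ take values in $(0,\pi)$, and $U_\pm^0-\vartheta_\infty=O(e^{-|z|})$ together with all derivatives.
\end{proposition}

\begin{proof}
We first follow $\partial S$, using \eqref{eq:derivatives}. On $(0,c)$ we have $x=0$, while $y$ first increases and then decreases back to $y(c)=0$. So $y>0$ on $(0,c)$. On $(c,\infty)$ we have $y=0$ and $x$ increases, so $x>0$. On $[0,\infty)+\ii\pi$ the function $y$ is constant. Its value is $\pi$, since $y_\tau\to1$ as $s\to+\infty$. By \eqref{eq:diagonal} we get $x(\ii\pi)=\pi$, and $x$ decreases along this side, so $x<\pi$ on it. The sides with $s<0$ are described by \eqref{eq:diagonal}.

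The level sets of $z$ in $S$ are the segments $s=\text{const}$. Along each of them both $x$ and $y$ are strictly increasing, by \eqref{eq:derivatives}. Hence $X$ is injective on $S$ and takes values in $[0,\pi]^2\times\R$. Moreover, $x\in\{0,\pi\}$ exactly on the closed sides where $g$ is imaginary, and $y\in\{0,\pi\}$ exactly on the closed sides where $g$ is real.

By Schwarz reflection, \eqref{eq:X} therefore defines an injective map $M\to\T^2\times\R$ with the stated symmetries. It is proper because $z=\log|\zeta|$. It is an immersion because on $M$ the zeros of $dw=d\zeta/\zeta$ are simple and coincide with the zeros and poles of $g$, which are simple too. For $s>c$, the function $y$ runs from $0$ to $\pi$ along each segment, with $y_\tau>0$. This gives the graph $U^0_+$. Its decay follows since $g-1$ is a holomorphic function of $e^{-w}$ vanishing at $0$. The lower ends are obtained from \eqref{eq:diagonal}.
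\end{proof}

\subsection{Nondegeneracy}
The next proof uses the correspondence between Jacobi fields and branched minimal surfaces due to Montiel--Ros \cite{MR} and Ejiri--Kotani \cite{EK}. We include the part that we need.

\begin{proposition}\label{prop:nondegenerate}
Every bounded symmetric solution of $Ju=0$ on $M$ is a multiple of $N_3$.
\end{proposition}

\begin{proof}
The form $|\II|^2dA=|dN|^2dA$ is smooth on $\overline M$. By conformal invariance and the removability of isolated singularities, $u$ extends smoothly to $\overline M$. Put $D=1+|g|^2$. Away from the four ramification points $\eta=0$ of $g$, the equation reads
\begin{equation}\label{eq:sphere}
D^2u_{g\bar g}+2u=0,
\end{equation}
which is $\Delta u+2u=0$ for the round metric pulled back by $N$. The involution $\iota(g,\eta)=(g,-\eta)$ preserves this equation and commutes with the two reflections. So we may treat the $\iota$-even and the $\iota$-odd part of $u$ separately.

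The even part descends to a bounded solution on $\Sp^2$ minus four points, hence to a first spherical harmonic. Being symmetric, it is a multiple of $N_3$.

Now let $u$ be odd, and put
\[
\Phi=u_{gg}+\frac{2\bar g}{D}\,u_g ,
\]
so that $\Phi\,dg^2$ is the $(2,0)$-part of the spherical Hessian of $u$. Differentiating \eqref{eq:sphere} gives $\Phi_{\bar g}=0$. At a ramification point $\eta$ is a local coordinate and $dg/d\eta$ has a simple zero, so $\Phi=O(|\eta|^{-3})$. At the two points over $g=\infty$ the differential $\Phi\,dg^2$ is regular, so $\Phi=O(|g|^{-4})$. As $\Phi$ is odd under $\iota$, it follows that $\eta^3\Phi$ is a polynomial in $g$ of degree at most two. The invariance of $u$ under $(g,\eta)\mapsto(-g,\eta)$ and $(g,\eta)\mapsto(\bar g,\bar\eta)$ gives
\[
\Phi=\frac{c_0+c_2g^2}{\eta^3},\qquad c_0,c_2\in\R .
\]

Consider the smooth $\R^3$-valued function
\[
Y=uN+\nabla^{\Sp^2}u=uN+\tfrac12D^2(u_gN_{\bar g}+u_{\bar g}N_g)
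\]
on $\overline M\setminus\{\eta=0\}$. By \eqref{eq:sphere} we have $Y_g=\frac12D^2\Phi N_{\bar g}$, that is,
\[
dY=\Re\Big[\Phi\cdot\big(1-g^2,\,-\ii(1+g^2),\,2g\big)\,dg\Big].
\]
The curves $g=t$ and $g=\ii t$, with $t\in\R\cup\{\infty\}$ and $\eta=\sqrt{t^4+q^2}>0$, are closed in $\overline M$ and avoid the ramification points. Integrating $dY_1$ over the first and $dY_2$ over the second gives
\[
\int_\R\frac{(1-t^2)(c_0\pm c_2t^2)}{(t^4+q^2)^{3/2}}\,dt=0
\]
for both signs. We substitute $t^2=qv$ and use \eqref{eq:AB} to obtain
\[
c_0\,(A-Bq)=0,\qquad c_2\,(B-Aq)=0 .
\]
Since $A>2B$ and $1<q<2$, neither bracket vanishes. So $\Phi=0$ and $Y$ is constant. Then $u=\langle Y,N\rangle$ is even under $\iota$, and therefore zero.
\end{proof}

\section{Deforming the ambient metric}\label{sec:IFT}

\subsection{The metrics}
For small $a,b\geq0$ let $f(\ell)$ and $h(\ell)$ be the solutions of
\[
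f''=-abf,\quad f(0)=1,\quad f'(0)=a,\qquad\quad h''=-abh,\quad h(0)=1,\quad h'(0)=-b .
\]
Let $(\ell_-,\ell_+)\ni0$ be the maximal interval on which both are positive. If $ab=0$, then $f=1+a\ell$ and $h=1-b\ell$. If $ab>0$, then
\begin{equation}\label{eq:fh}
f=\frac{\sin(r_0+\eps\ell)}{\sin r_0},\qquad h=\frac{\cos(r_0+\eps\ell)}{\cos r_0},\qquad\eps=\sqrt{ab},\qquad\tan r_0=\sqrt{b/a}.
\end{equation}
In all cases $f'\geq0\geq h'$ on $(\ell_-,\ell_+)$, and $hf'-fh'=a+b$.

Fix a smooth function $\chi\colon\R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$. Define $\ell=\ell(z)$ by
\[
\frac{d\ell}{dz}=\chi(\ell)\,h(\ell)+(1-\chi(\ell))\,f(\ell),\qquad\ell(0)=0 .
\]
Either $h$ has a simple zero at $\ell_+$, or $h\equiv1$ and $\ell_+=\infty$. The same holds for $f$ at $\ell_-$. So $\ell$ is a diffeomorphism from $\R$ onto $(\ell_-,\ell_+)$. For $\mu>0$ we consider the symmetric metric
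\begin{equation}\label{eq:metric}
G_{a,b,\mu}=f^2dx^2+\mu^2h^2dy^2+d\ell^2\qquad\text{on }\T^2\times\R .
\end{equation}
In the coordinates $(x,y,z)$ it depends continuously on $(a,b,\mu)$ in $C^\infty_{\rm loc}$, and $G_{0,0,1}$ is the standard flat metric. Put $z_0=c+3$. We take $a,b$ so small that
\begin{equation}\label{eq:small}
a+b\le\tfrac14,\qquad\pm\ell(\pm z_0)\geq1,\qquad\ell(z)\le2z\quad\text{for }z\geq0 .
\end{equation}

\subsection{The equation on the ends}
For $z\geq z_0$ we have $d\ell=h\,dz$, so the metric is $f^2dx^2+h^2(dz^2+\mu^2dy^2)$. Put
\[
\omega=\frac fh,\qquad\alpha=(\log f)_z=\frac{hf'}f,\qquad\beta=(\log\omega)_z=\frac{a+b}f .
\]
Since $f\geq1\geq h$ there, a direct computation gives
\begin{equation}\label{eq:coefficients}
0\le\alpha\le\beta\le a+b,\qquad\alpha_z=-\alpha\beta-abh^2,\qquad\beta_z=-\alpha\beta .
\end{equation}
In the following, $\nabla$, $\Delta$ and $\operatorname{div}$ refer to the flat metric $dz^2+\mu^2dy^2$. The graph $x=U(y,z)$ has area element $\mu h^2W\,dy\,dz$, where $W=\sqrt{1+\omega^2|\nabla U|^2}$. Its mean curvature in the direction of increasing $x$ is therefore a positive multiple of
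\begin{equation}\label{eq:end}
\begin{split}
\mathcal M_+(U)&=\frac{W^3}{f^2}\operatorname{div}\frac{f^2\nabla U}{W}\\
&=\Delta U+2\alpha U_z+\omega^2\Big(|\nabla U|^2\Delta U-\nabla^2U(\nabla U,\nabla U)+(2\alpha-\beta)|\nabla U|^2U_z\Big).
\end{split}
\end{equation}
For $z\le-z_0$ the metric is $\mu^2h^2dy^2+f^2(dz^2+dx^2)$. We define $\mathcal M_-(U)$ for graphs $y=U(x,z)$ in the same way. Here $z$ is replaced by $-z$, the roles of $f$ and $h$ are exchanged, the flat metric is $dz^2+dx^2$, and $\omega=\mu h/f$. The analogue of \eqref{eq:coefficients} holds.

\subsection{Function spaces}
Fix $\sigma\in(0,1)$. Let $C^{j,\sigma}_*$ be the space of symmetric functions $u$ on $M$ such that $\cosh(z/2)\,u$ has finite $C^{j,\sigma}(M)$-norm. Let $\chi_\pm(z)$ be cutoff functions which equal $0$ for $\pm z\le z_0$ and $1$ for $\pm z\geq z_0+1$. We work with the Banach spaces
\[
\mathcal E=C_*^{2,\sigma}\oplus\R\chi_+\oplus\R\chi_-,\qquad\mathcal F=C_*^{0,\sigma}.
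\]
The following consequence of Proposition \ref{prop:nondegenerate} is proved in Appendix \ref{app:linear}.

\begin{lemma}\label{lem:linear}
The operator $J\colon\mathcal E\to\mathcal F$ is bounded. Its kernel is $\R N_3$, and its image is $\{F\in\mathcal F\mid\int_MFN_3\,dA=0\}$.
\end{lemma}

Choose a smooth symmetric vector field $V$ along $M$ with $\langle V,N\rangle>0$, such that $V=\pm\partial_x$ for $z\geq z_0-1$ and $V=\pm\partial_y$ for $z\le-z_0+1$. For $u\in\mathcal E$ put
\[
M_u=\{P+u(P)V(P)\mid P\in M\}.
\]
If $\|u\|_{\mathcal E}$ is small, then $M_u$ is a properly embedded symmetric surface by Proposition \ref{prop:model}. Its parts in $\{z\geq z_0\}$ and $\{z\le-z_0\}$ are the graphs
\[
x=\pm U_+,\quad U_+=U^0_++u,\qquad\text{and}\qquad y=\pm U_-,\quad U_-=U^0_--u,
\]
with $0<U_\pm<\pi$. Let $H$ be the mean curvature of $M_u$ with respect to $G_{a,b,\mu}$, regarded as a function on $M$. Define
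\[
F_{a,b}(u,\mu)=(1-\chi_+-\chi_-)\,H+\chi_+\mathcal M_+(U_+)-\chi_-\mathcal M_-(U_-).
\]
This is a positive function times $H$. So $F_{a,b}(u,\mu)=0$ if and only if $M_u$ is minimal for $G_{a,b,\mu}$.

\begin{lemma}\label{lem:uniform}
There is a ball $\mathcal B\subset\mathcal E\times\R$ around $(0,1)$ such that, for small $(a,b)$, the maps $F_{a,b}\colon\mathcal B\to\mathcal F$ are smooth. As $(a,b)\to(0,0)$, they and their first derivatives converge uniformly on $\mathcal B$ to those of $F_{0,0}$.
\end{lemma}

\begin{proof}
On $\{|z|\le z_0+2\}$ this follows from the smooth convergence of the metrics. On the upper ends, \eqref{eq:end} is a polynomial in $\mu^{-1}$ and in the first and second derivatives of $U_+$. These derivatives are bounded affine functions of $u$ with values in $C_*^{0,\sigma}$. By \eqref{eq:coefficients}, $\alpha$ and $\beta$ tend to $0$ in $C^1([z_0,\infty))$. This takes care of the linear terms.

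The cubic terms decay like $e^{-3z/2}$, which exceeds the decay required in $\mathcal F$ by a factor $e^{-z}$. So it suffices to show that $e^{-z}(\omega^2-1)\to0$ in $C^1([z_0,\infty))$. This holds because $\omega(z_0)\to1$, $\omega_z=\beta\omega$, and
\begin{equation}\label{eq:omega}
\omega(z_0)\le\omega(z)\le\omega(z_0)\,e^{(a+b)(z-z_0)} .
\end{equation}
The lower ends are treated in the same way.
\end{proof}

\subsection{Solving the equation}
The parameter $\mu$ compensates for the cokernel of $J$. Let $o\in M$ be the point $w=0$, where $N_3=1$, and put $\mathcal E_0=\{u\in\mathcal E\mid u(o)=0\}$.

\begin{lemma}\label{lem:iso}
The derivative $L=dF_{0,0}(0,1)\colon\mathcal E_0\times\R\to\mathcal F$ is an isomorphism.
\end{lemma}

\begin{proof}
Since $M$ is minimal for $G_{0,0,1}$,
\[
L(u,\dot\mu)=\rho\,\big(J(\langle V,N\rangle u)+\dot\mu\,\psi\big).
\]
Here $\rho$ is a positive function, and $\psi\in\mathcal F$ is the derivative at $\mu=1$ of the mean curvature $H_\mu$ of $M$ in the metric $G_{0,0,\mu}=dx^2+\mu^2dy^2+dz^2$. Both $\rho$ and $\langle V,N\rangle$ are of the form $1+O(e^{-2|z|})$, with derivatives. Multiplication by them is an automorphism of $\mathcal F$ and of $\mathcal E_0$, respectively. By Lemma \ref{lem:linear} it remains to show that $\int_M\psi N_3\,dA\neq0$.

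In the flat metric $G_{0,0,\mu}$ we have $\Delta_Mz=H_\mu\,dz(N_\mu)$, where $N_\mu$ is the unit normal. Each upper end has asymptotic circumference $2\pi\mu$, and each lower end has $2\pi$. The divergence theorem gives
\[
\int_MH_\mu\,dz(N_\mu)\,dA_\mu=4\pi(\mu-1).
\]
The integrand decays exponentially, and $H_1=0$. Differentiating at $\mu=1$ yields $\int_M\psi N_3\,dA=4\pi$.
\end{proof}

\begin{proposition}\label{prop:IFT}
There are $\delta>0$ and $K>0$ with the following property. For every $(a,b)\in[0,\delta]^2$ there are $u\in\mathcal E_0$ and $\mu=\mu(a,b)\in[\frac12,2]$ such that $M_u$ is a smooth embedded minimal surface for $G_{a,b,\mu}$, and
\begin{enumerate}
\item the limits $\vartheta^\pm(a,b)=\lim_{z\to\pm\infty}U_\pm$ lie in $(\frac\pi4,\frac\pi2)$;
\item $\mu$ and $\vartheta^\pm$ are continuous on $[0,\delta]^2$, with $\mu(0,0)=1$ and $\vartheta^\pm(0,0)=\vartheta_\infty$;
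\item $\|u\|_{\mathcal E}\le K$, and on the ends
\begin{equation}\label{eq:decay}
|U_\pm-\vartheta^\pm|\le Ke^{-|z|/2},\qquad\omega|\nabla U_\pm|\le Ke^{-|z|/4}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a closed ball $\mathcal B_0\subset\mathcal B\cap(\mathcal E_0\times\R)$ around $(0,1)$ on which $\|\mathrm{Id}-L^{-1}dF_{0,0}\|\le\frac14$. We take it so small that $M_u$ is embedded, $\mu\in[\frac12,2]$, and the limits of $U_\pm$ lie in $(\frac\pi4,\frac\pi2)$ throughout $\mathcal B_0$. The last condition can be met by Proposition \ref{prop:period}.

We have $F_{0,0}(0,1)=0$. By Lemma \ref{lem:uniform} there is $\delta>0$ such that for $(a,b)\in[0,\delta]^2$ the map $\mathrm{Id}-L^{-1}F_{a,b}$ has Lipschitz constant at most $\frac12$ on $\mathcal B_0$ and moves the center by at most half the radius. It is thus a contraction of $\mathcal B_0$, and $F_{a,b}$ has exactly one zero $(u,\mu)$ in $\mathcal B_0$. The surface $M_u$ is smooth by elliptic regularity. This proves (1). Point (3) follows from the definition of $\mathcal E$, together with \eqref{eq:small} and \eqref{eq:omega}.

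For (2), let $(a_n,b_n)\to(a,b)$, with solutions $(u_n,\mu_n)$. Along a subsequence, $\mu_n$ and the coefficients of $\chi_\pm$ in $u_n$ converge, and the $C_*^{2,\sigma}$-components converge in $C^2_{\rm loc}$. The limit lies in $\mathcal B_0$ by lower semicontinuity of the norm, and it is a zero of $F_{a,b}$. By uniqueness it is the solution for $(a,b)$.
\end{proof}

\section{Building the surface}\label{sec:building}

In this section we prove Theorem \ref{thm:existence}. Let $k_0$ be an integer with $k_0\geq\max\{2/\delta,\,2z_0\}$, and let $k,m\geq k_0$.

\subsection{Choice of the parameters}
For $\nu\in[\frac12,2]$ the equations
\begin{equation}\label{eq:closing}
a(a+b)=\frac1{k^2},\qquad b(a+b)=\frac1{\nu^2m^2}
\end{equation}
have a unique positive solution $(a(\nu),b(\nu))$, which depends continuously on $\nu$. It satisfies $a\le1/k\le\delta$ and $b\le2/m\le\delta$. The map $\nu\mapsto\mu(a(\nu),b(\nu))$ is a continuous self-map of $[\frac12,2]$, so it has a fixed point. We fix one, and let $a,b,u$ and $\mu=\nu$ be the corresponding data from Proposition \ref{prop:IFT}.

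By \eqref{eq:closing}, the constants in \eqref{eq:fh} satisfy
\begin{equation}\label{eq:scales}
\eps=\frac{\sin r_0}k=\frac{\cos r_0}{\mu m},\qquad r_0\le\tan r_0=\frac k{\mu m}\le\frac{2k}m .
\end{equation}
Consequently the equations
\begin{equation}\label{eq:cover}
x=k\theta,\qquad y=m\varphi,\qquad r=r_0+\eps\ell(z)
\end{equation}
define a $km$-fold covering $\Sp^3\setminus(C\cup C^\perp)\to\T^2\times\R$, under which $\eps^2G_{a,b,\mu}$ pulls back to the round metric. Let $\Sigma^\circ$ be the preimage of $M_u$. It is a properly embedded minimal surface in $\Sp^3\setminus(C\cup C^\perp)$, invariant under $D_k\times D_m$. We define $\Sigma_{k,m}$ to be its closure in $\Sp^3$.

\subsection{Closing the ends}
Put $r_1=r_0+\eps\ell(z_0)$. In $\{r\geq r_1\}$ the surface $\Sigma^\circ$ consists of the $2k$ disjoint graphs
\begin{equation}\label{eq:wings}
\theta=\Theta_{j}^\pm(r,\varphi)=\frac{2\pi j\pm U_+(m\varphi,z)}k,\qquad j=0,\dots,k-1 .
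\end{equation}
Their domain is the cap $\{r\geq r_1\}$ of a hemisphere, with metric $dr^2+\cos^2r\,d\varphi^2$, punctured at the pole $r=\pi/2$. In this metric
\begin{equation}\label{eq:slope}
\sin r\,|\nabla\Theta_j^\pm|=\omega|\nabla U_+| .
\end{equation}
By \eqref{eq:decay}, each $\Theta_j^\pm$ has a limit at the pole and its gradient tends to zero there. So it extends as a $C^1$ function. The minimal graph equation
\[
\operatorname{div}\frac{\sin^2r\,\nabla\Theta}{\sqrt{1+\sin^2r\,|\nabla\Theta|^2}}=0
\]
has smooth coefficients near the pole and holds away from it. Cutting off a disc of radius $t$ around the pole produces an error $O(t)$ in its weak form, so it holds weakly across the pole. A $C^1$ weak solution of this elliptic equation is smooth (see for instance \cite{GT}).

Thus the graphs \eqref{eq:wings} close up to smooth minimal discs. They meet $C^\perp$ at the $2k$ distinct points
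\begin{equation}\label{eq:poles}
\theta=\frac{2\pi j\pm\vartheta^+(a,b)}k ,
\end{equation}
and so they remain disjoint. In the same way the lower ends give $2m$ disjoint smooth discs, each meeting $C$ in one point. Hence $\Sigma_{k,m}$ is a smooth closed embedded minimal surface.

\subsection{Topology}
The image of the hexagon $S$ is a connected piece of $\Sigma_{k,m}$ which meets all four walls of a chamber of $D_k\times D_m$. Therefore $\Sigma_{k,m}$ is connected. It is orientable because it is embedded in $\Sp^3$. Since $M$ is a torus with four punctures, the Euler characteristic of $\Sigma_{k,m}$ is $-4km+2k+2m$, and its genus is $2km-k-m+1$.

By \eqref{eq:small} and \eqref{eq:scales},
\begin{equation}\label{eq:r1}
r_1\le r_0+2\eps z_0\le r_0\Big(1+\frac{2z_0}k\Big)\le2r_0\le\frac{4k}m .
\end{equation}
So for $4k/m\le\varrho<\pi/2$ the set $\Sigma_{k,m}\cap\{r\geq\varrho\}$ consists of the $2k$ discs \eqref{eq:wings}, restricted to the cap $\{r\geq\varrho\}$.

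\subsection{Comparison with the Lawson surfaces}
Each of the points \eqref{eq:poles} is fixed by the rotation $\varphi\mapsto\varphi+2\pi/m$, which acts on its tangent plane with order $m\geq3$. These points are therefore umbilics. They are all the points of $\Sigma_{k,m}\cap C^\perp$, and they are not equally spaced because $0<\vartheta^+<\pi/2$.

On the other hand, consider a Lawson surface $\xi_{p,n}$ of genus $pn\geq2$. The vertices of its tessellation by geodesic quadrilaterals are $2n+2$ equally spaced points on one great circle and $2p+2$ equally spaced points on the polar circle \cite{Lawson}. By rotational symmetry, the Hopf differential vanishes at them to order at least $p-1$ and $n-1$, respectively. This accounts for all its $4pn-4$ zeros. A great circle containing more than four umbilics of $\xi_{p,n}$ must thus be one of these two circles, and the umbilics on it are equally spaced. As $2k>4$, the surface $\Sigma_{k,m}$ is not congruent to $\xi_{p,n}$. This completes the proof of Theorem \ref{thm:existence}. \qed

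\section{The limit \texorpdfstring{$m\to\infty$}{m to infinity}}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Fix $k\geq k_0$ and let $m\to\infty$. Whichever fixed point $\nu$ was chosen, \eqref{eq:closing} gives $(a,b)\to(1/k,0)$. By Proposition \ref{prop:IFT},
\[
\vartheta^+(a,b)\to\vartheta_k:=\vartheta^+(1/k,0)\in(\tfrac\pi4,\tfrac\pi2),\qquad\text{and}\qquad\lim_{k\to\infty}\vartheta_k=\vartheta_\infty .
\]
By \eqref{eq:scales} and \eqref{eq:r1}, the numbers $\eps$, $r_0$ and $r_1$ tend to zero.

Fix $\varrho>0$. On $\{r\geq\varrho\}$ we have $z\geq(\varrho-r_0)/(2\eps)\to\infty$. By \eqref{eq:decay} and \eqref{eq:slope}, the functions $\Theta^\pm_j$ converge there in $C^1$ to the constants $(2\pi j\pm\vartheta_k)/k$. By elliptic estimates the convergence is smooth on compact subsets of $\Sp^3\setminus C$.

It remains to see that no area concentrates on $C$. Below, $K$ denotes constants independent of $m$ and $\varrho$. The graphs \eqref{eq:wings} have bounded slope, so the area of $\Sigma_{k,m}\cap\{r_1\le r\le\varrho\}$ is at most $Kk\varrho$. With respect to $G_{a,b,\mu}$, the area of $M_u\cap\{|z|\le z_0\}$ is at most $K$. Since $f\le1$ for $\ell\le0$, the area of the lower ends is at most
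\[
K\int_{-\infty}^{-z_0}f^2\,dz\le K\int_{\ell_-}^0f\,d\ell\le K\,\frac{r_0}\eps .
\]
Using \eqref{eq:cover} and \eqref{eq:scales} we find
\[
\operatorname{Area}\big(\Sigma_{k,m}\cap\{r\le r_1\}\big)\le K\,km\,(\eps^2+\eps r_0)\le Kmr_0^2\le K\,\frac{k^2}m\longrightarrow0 .
\]
As $\varrho$ was arbitrary, varifold convergence follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:parity}]
If $k$ is even, the set of angles $(2\pi j\pm\vartheta_k)/k$ is invariant under adding $\pi$. The hemispheres then pair up to $k$ great spheres, which are not equally spaced since $\vartheta_k\neq\pi/2$.

If $k$ is odd, two of these angles can differ by $\pi$ modulo $2\pi$ only if $2\vartheta_k$ is an odd multiple of $\pi$. This is not the case, so the support of the limit contains no great sphere. If it were the image of a smooth closed immersed minimal surface, an open piece of that surface would lie in one of the hemispheres. By unique continuation the image would then contain a whole great sphere, a contradiction.
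\end{proof}

\begin{remark}\label{rem:tower}
For $(a,b)=(1/k,0)$ the metric \eqref{eq:metric} is Euclidean, written in cylindrical coordinates with radius $k+\ell$, angle $x/k$ and height $\mu y$. The arguments of Section \ref{sec:building} turn the corresponding solution into an embedded singly periodic minimal surface in $\R^3$, of genus $k$ and with $2k$ ends in the quotient. This is the local model of $\Sigma_{k,m}$ along $C$. Singly periodic surfaces of this general type were constructed by Yol \cite{Yol}. The feature relevant to $\Sp^3$ is that here, by \eqref{eq:decay}, all $2k$ asymptotic half-planes contain the axis.
\end{remark}

\appendix
\section{The Jacobi operator on weighted spaces}\label{app:linear}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
On each end, $w=s+\ii\tau$ with $\tau\in\R/2\pi\Z$ is a conformal coordinate. The induced metric is $\lambda^2|dw|^2$ with $\lambda=\frac12(|g|+|g|^{-1})$. We have
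\[
\lambda=1+O(e^{-2|s|}),\qquad|\II|^2=O(e^{-2|s|}),\qquad N_3=O(e^{-|s|}),
\]
together with all derivatives. Hence $J\colon\mathcal E\to\mathcal F$ is bounded and $N_3\in\mathcal E$. The kernel is given by Proposition \ref{prop:nondegenerate}. Green's formula shows that $\int_M(Ju)N_3\,dA=0$ for all $u\in\mathcal E$.

Conversely, let $F\in\mathcal F$ satisfy $\int_MFN_3\,dA=0$. On each end we first solve
\[
(\partial_s^2+\partial_\tau^2)v=\lambda^2\chi_\pm F,\qquad v=O(e^{-|s|/2}).
\]
For the part of the right-hand side that is independent of $\tau$, we integrate twice from infinity. For the part with zero mean on each circle, we convolve with the Green's function of the flat cylinder. On such functions its kernel decays like $e^{-|s-s'|}$, which is faster than the weight. Both operations respect the symmetries. After a cutoff, Schauder estimates show that we obtain $v\in C_*^{2,\sigma}$ with
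\[
F_1:=F-Jv=O(e^{-5|z|/2}),\qquad\int_MF_1N_3\,dA=0 .
\]

The function $e^{\mp w}$ is a coordinate of $\overline M$ at the puncture, with area form $e^{-2|s|}ds\,d\tau$. So $F_1\,dA$ is a bounded multiple of a smooth area form on $\overline M$. By conformal invariance, $Ju_1=F_1$ is thus a self-adjoint elliptic equation on the closed surface $\overline M$, with smooth coefficients and bounded right-hand side. Its symmetric kernel is $\R N_3$. The Fredholm alternative gives a symmetric solution $u_1$, which lies in $W^{2,p}(\overline M)$ for all $p<\infty$, and hence in $C^1(\overline M)$.

On each end, $u_1$ therefore differs from a constant by $O(e^{-|z|})$. By symmetry the constants agree on the two upper ends, and likewise on the two lower ends. Schauder estimates on cylinders of unit length now give $u_1\in\mathcal E$, and $J(v+u_1)=F$.
\end{proof}

\end{document}
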